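\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Fdb}{\mathbb F}
\newcommand{\Cdb}{\mathbb C}
\newcommand{\Rdb}{\mathbb R}
\newcommand{\Zdb}{\mathbb Z}
\newcommand{\Hdb}{\mathbb H}
\newcommand{\Qdb}{\mathbb Q}
\newcommand{\Ndb}{\mathbb N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\KG}{KK^{\Gamma}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Classification of real structures]{Classification of real structures and finite group actions on simple nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the real case of the Elliott classification theorem: unital real $C^*$-algebras whose complexifications are simple, separable, nuclear, $\cZ$-stable and satisfy the UCT are classified by united $K$-theory and traces. The new case is the stably finite one. In that case we also classify the strongly outer actions of a finite group on such algebras, real or complex, by equivariant $KK$-theory and traces. In particular the Jiang--Su algebra and the CAR algebra each have exactly one real structure up to conjugacy.
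\end{abstract}

\maketitle

\section{Introduction}

St{\o}rmer and Giordano proved that the hyperfinite II$_1$ factor has only one real structure up to conjugacy \cite{Sto,Gio1}. Here a {\em real structure} is a conjugate linear $*$-automorphism of period 2, and its fixed points are a {\em real form} of the algebra. For $C^*$-algebras the corresponding classification problem has been solved in the purely infinite simple nuclear case by Boersema, Ruiz and Stacey \cite{BRS}. In the stably finite case, the classification theorems known to us assume that the real form itself has a good approximation, for example that it is AF \cite{Gio2,St1} (see also \cite{St2}). By contrast, all unital simple separable nuclear $\cZ$-stable complex $C^*$-algebras satisfying the universal coefficient theorem (UCT) are classified by $K$-theory and traces \cite{GLN,EGLN,TWW,CETWW,CGSTW}. As usual we call these algebras {\em classifiable}.

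In the present paper we classify all real forms of classifiable algebras. Two of them are isomorphic if and only if they have the same united $K$-theory, class of the unit, trace simplex with its involution, and pairing of traces with $K_0$ (Corollary \ref{real}). Nothing is assumed about the real structure.

Blecher, Cecco and Kalantar \cite{BCK} view a real structure as an action of $\Zdb_2$, and study it together with the action of a group $G$. For finite $G$ they use averaging to show that injectivity and envelopes are insensitive to both kinds of symmetry. We take the same viewpoint on the isomorphism problem. Our main result (Theorem \ref{main}) is that strongly outer actions of a finite group on stably finite classifiable algebras, or on their real forms, are classified up to conjugacy by equivariant $KK$-theory and traces. There is no restriction on the trace simplex. To our knowledge this is new in the complex case too. It is a $C^*$-algebraic counterpart of Jones's theorem on outer actions on the hyperfinite factor \cite{Jo}, and a stably finite counterpart, for finite groups, of the theorem of Gabe and Szab\'o \cite{GS2}. Izumi's classification \cite{Iz} requires the Rokhlin property, which no action of a nontrivial finite group on the Jiang--Su algebra $\cZ$ can have.

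Section \ref{prel} lists the results that we quote and proves two preliminary lemmas. In Section \ref{rokh} we show that, modulo elements which are uniformly small in trace, the Rokhlin property holds for all the actions that we consider. Section \ref{lifts} adapts the classification of lifts due to Schafhauser \cite{Sch1} and to Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}. The main new step is Theorem \ref{exist} in Section \ref{class}, which replaces a $*$-homomorphism by an equivariant one. From there we reach an isomorphism by an argument modeled on \cite{Sch2}. The UCT is needed only at the very end. In Section \ref{ex} we determine the real structures in some standard algebras.

We assume familiarity with $KK$-theory, for which see \cite{Kas,Sk}, and \cite{Schr,Boe} in the real case. Throughout, $G$ is a finite group and $\Fdb$ is $\Rdb$ or $\Cdb$. We set
$$\Gamma = G \; \; \text{ if } \Fdb = \Cdb, \qquad \Gamma = G \times \Zdb_2 \; \; \text{ if } \Fdb = \Rdb, \qquad n = |\Gamma| .$$
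A {\em $\Gamma$-algebra} is a complex $C^*$-algebra with an action of $\Gamma$, in which elements of $G$ act by linear $*$-automorphisms and the other elements by conjugate linear ones. A {\em morphism} is an equivariant complex linear $*$-homomorphism. If $\Fdb = \Rdb$ then complexification $A \mapsto A_c$ is an equivalence between real $G$-$C^*$-algebras and $\Gamma$-algebras (see e.g.\ \cite{BCK}), so both fields can be treated at once. For real structures alone, take $G$ trivial and $\Fdb = \Rdb$.

The invariant elements of a $\Gamma$-algebra form a $C^*$-algebra over $\Fdb$. For a finite $\Gamma$-set $V$ we write $M_V$ for the $\Gamma$-algebra of matrices indexed by $V$, with $g(e_{s,t}) = e_{gs,gt}$. The universal UHF algebra $\cQ$ is a $\Gamma$-algebra with its matrix units invariant. Tensor products have the diagonal action. We write $T(A)$ for the tracial states of $A$, with the action $(g\tau)(a) = \tau(g^{-1}a)$ for selfadjoint $a$. For morphisms, $\psi \sim \psi'$ means that $\psi' = \Ad u \circ \psi$ for an invariant unitary $u$. We write $\psi \approx \psi'$ if $\psi'$ is a point-norm limit of such conjugates of $\psi$.

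A $\Gamma$-algebra $B$ is {\em admissible} if it is unital, simple, separable, nuclear and $\cZ$-stable, $T(B) \neq \emptyset$, and the action of $G$ is {\em strongly outer}. The last condition means that for each $g \in G \setminus \{1\}$ and each $g$-invariant $\tau \in T(B)$, the extension of $g$ to $\pi_\tau(B)''$ is not inner. Note that it puts no condition on the conjugate linear automorphisms.

\section{$KK$-theory and sequence algebras} \label{prel}

For separable $\Gamma$-algebras $A$ and $I$ let $\KG(A,I)$ be Kasparov's $G$-equivariant group of the corresponding algebras over $\Fdb$. For nonseparable $I$ we take the inductive limit over separable invariant subalgebras. We write Kasparov products as compositions, and $\kappa_c$ for the image of $\kappa$ in ordinary complex $KK$-theory. A class $\kappa \in \KG(A,B)$ is {\em unital} if $\kappa \circ [1_A] = [1_B]$ in $\KG(\Cdb,B)$.

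A {\em module} will be a countably generated Hilbert $I$-module $H$ with a compatible action of $\Gamma$. A {\em representation} is a morphism $A \to \mathcal L(H)$, possibly degenerate. We write $S \equiv T$ if $S-T$ is compact. Representations $\sigma_+ \equiv \sigma_-$ define a class $[\sigma_+,\sigma_-] \in \KG(A,I)$, and $[\sigma_1,\sigma_2] + [\sigma_2,\sigma_3] = [\sigma_1,\sigma_3]$.

Kasparov \cite{Kas} works over both fields and with a compact group action. We use the following parts of his theory (see also \cite{Sk}). Here $A$ is separable.
\begin{itemize}
\item [(K1)] A cycle representing $0$ becomes operator homotopic to a degenerate cycle after a degenerate cycle is added to it.
\item [(K2)] If $A$ is nuclear then every extension of $\Gamma$-algebras induces a natural long exact sequence for $\KG_*(A,\cdot)$.
\item [(K3)] Let $0 \to I \to E \overset{p}{\to} A \to 0$ be an extension of separable $\Gamma$-algebras, with $A$ nuclear. Its class in the group ${\rm Ext}$ is the image of $[\id_A]$ under the boundary map. Hence if $[\id_A] \in p_* \KG(A,E)$, there are representations $\sigma$ on a module $H$ and $\rho$ on $I \oplus H$ with $\rho(p(x)) \equiv x \oplus \sigma(p(x))$ for $x \in E$.
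\end{itemize}

In the complex case, (2) below is the stable uniqueness theorem of Dadarlat and Eilers \cite{DE} and Gabe and Szab\'o \cite{GS1}. We follow their method.

\begin{lemma} \label{stab} Let $A$ and $I$ be separable $\Gamma$-algebras.
\begin{itemize}
\item [(1)] Every class in $\KG(A,I)$ is $[\Ad u \circ \sigma, \sigma]$ for a representation $\sigma$ and an invariant unitary $u$ with $\Ad u \circ \sigma \equiv \sigma$.
\item [(2)] If $[\psi_+,\psi_-] = 0$ then there are a representation $\sigma$ and invariant unitaries $u_l \equiv 1$ with $\Ad u_l \circ (\psi_+ \oplus \sigma) \to \psi_- \oplus \sigma$ pointwise in norm.
\end{itemize}
\end{lemma}

\begin{proof} By the usual normalizations we may write cycles as $(\pi_+,\pi_-,T)$, with $T : H_+ \to H_-$ an invariant contraction. Replace $\pi_\pm$ by $\pi_\pm \oplus 0$, and $T$ by the unitary
$$\begin{bmatrix} T & -(1-TT^*)^{1/2} \\ (1-T^*T)^{1/2} & T^* \end{bmatrix} .$$
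This respects classes, direct sums, degeneracy and operator homotopies. A cycle whose operator is unitary is isomorphic to one whose operator is $1$.

(1)\ By the above each class is some $[\sigma_+,\sigma_-]$. After adding infinitely many copies of $\sigma_+ \oplus \sigma_-$ to both entries, they are conjugate by an invariant unitary.

(2)\ Apply the first paragraph to the homotopy in (K1). We obtain $\sigma$ and a norm continuous path $(w_t)$ of invariant unitaries, commuting with $\psi_+ \oplus \sigma$ modulo the compact operators $\mathcal K$, such that $w_0 = 1$ and $\Ad w_1 \circ (\psi_+ \oplus \sigma) = \psi_- \oplus \sigma$. Let $D = (\psi_+ \oplus \sigma)(A) + \mathcal K$. Then $w_1 = e^{k_1} \cdots e^{k_m}$ for invariant skewadjoint $k_j$ with $[k_j,D] \subset \mathcal K$. Let $(f_l)$ be an invariant approximate identity of $\mathcal K$ which is quasicentral for $D$. The derivations $[f_l k_j f_l, \, \cdot \,]$ of $D$ are uniformly bounded and converge pointwise to $[k_j, \, \cdot \,]$. So their exponentials converge pointwise too, and $u_l = e^{f_l k_1 f_l} \cdots e^{f_l k_m f_l}$ will do.
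\end{proof}

For a unital $\Gamma$-algebra $B$ let $B_\infty = \ell^\infty(B)/c_0(B)$, and let $\iota : B \to B_\infty$ be the inclusion as constant sequences. If $B$ is admissible we have the {\em trace-kernel extension}
$$0 \longrightarrow J_B \longrightarrow B_\infty \overset{q}{\longrightarrow} B^\infty \longrightarrow 0 ,$$
where $J_B$ is given by the sequences with $\sup_{\tau \in T(B)} \tau(b_k^* b_k) \to 0$. We regard $B$ as a subalgebra of both $B_\infty$ and $B^\infty$. The {\em limit traces} $(b_k) \mapsto \lim_\omega \tau_k(b_k)$, for $\tau_k \in T(B)$ and free ultrafilters $\omega$, form a faithful family on $B^\infty$. A {\em reparametrization} is a map $r : \Ndb \to \Ndb$ with $r(k) \to \infty$. It induces morphisms $r^* : (b_k) \mapsto (b_{r(k)})$ of $B_\infty$ and $B^\infty$.

We quote the following facts from the complex theory. None of them involves the action. The algebra $B$ is admissible, and $S$ denotes a separable selfadjoint subset.
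\begin{itemize}
\item [(C1)] For $S \subset B^\infty$, the algebra $B^\infty \cap S'$ contains a unital copy of each $M_k$, and hence of $\cQ$ (see \cite{CETWW}).
\item [(C2)] For $S \subset B^\infty$, each unitary in $B^\infty \cap S'$ is $e^k$ for a skewadjoint $k \in B^\infty \cap S'$. Two $*$-homomorphisms from a separable nuclear $C^*$-algebra into $B^\infty$ which agree on all traces of $B^\infty$ are unitarily equivalent \cite{CETW}.
\item [(C3)] For $S \subset B_\infty$ we have $q(B_\infty \cap S') = B^\infty \cap q(S)'$ (see \cite{KR,CGSTW}).
\item [(C4)] Each $S \subset J_B$ lies in a separable $C^*$-subalgebra of $J_B$ which is stable and $\cZ$-stable. These two properties pass to inductive limits of sequences of separable algebras (see \cite{CGSTW}).
\item [(C5)] Let $I$ be separable, stable and $\cZ$-stable, and let $C$ be unital, separable and nuclear. Suppose that the unital $*$-homomorphism $\beta : C \to M(I)/I$ is {\em full}, that is, $\beta(c)$ generates $M(I)/I$ as an ideal for each $c \neq 0$. Then $\beta$ is unitarily equivalent to its direct sum with the image in $M(I)/I$ of any unital $*$-homomorphism $C \to M(I)$ (\cite{EK,KN}; see also \cite{CGSTW}).
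\end{itemize}

Part (3) of the next lemma is the equivariant form of a device from \cite{Gab}.

\begin{lemma} \label{reind} Let $B$ be admissible, let $A$ be a unital separable $\Gamma$-algebra, and let $\psi, \psi' : A \to B_\infty$ be unital morphisms.
\begin{itemize}
\item [(1)] If $\psi \approx \psi'$ then $\psi \sim \psi'$.
\item [(2)] If $q\psi = q\psi'$, and $A'$ is a separable invariant $C^*$-subalgebra of $A_\infty$ containing $A$, then $\psi$ and $\psi'$ extend to morphisms $A' \to B_\infty$ which agree modulo $J_B$.
\item [(3)] If $r^*\psi \sim \psi$ for every reparametrization $r$, then $\psi \sim \iota \chi$ for a unital morphism $\chi : A \to B$.
\end{itemize}
\end{lemma}

\begin{proof} By averaging and polar decomposition, invariant unitaries in $B_\infty$ lift to sequences of invariant unitaries. So (1) is the usual diagonal argument. For the rest choose maps $\psi_k, \psi'_k : A \to B$ with $\psi(a) = (\psi_k(a))$ and $\psi'(a) = (\psi'_k(a))$.

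(2)\ Take a countable dense invariant $*$-subalgebra of $A'$ over $\Qdb[i]$ which meets $A$ densely. Fix a representing sequence $(a_m)$ for each of its elements, using constant sequences for those in $A$. We send $(a_m)$ to $(\psi_k(a_{m(k)}))_k$ and to $(\psi'_k(a_{m(k)}))_k$. We need these maps to be contractive, to preserve the algebraic operations and the action, and to agree modulo $J_B$. These are countably many conditions of the form $\lim_k d(m(k),k) = 0$, where $d \geq 0$ satisfies $\lim_m \limsup_k d(m,k) = 0$. They all hold if $m(k) \to \infty$ slowly enough.

(3)\ Let $F \subset A$ be finite and $\epsilon > 0$. We claim that for all large $k$ and $l$ there is an invariant unitary $u \in B$ with $\| u \psi_k(a) u^* - \psi_l(a) \| < \epsilon$ for $a \in F$. Otherwise this fails for pairs $(k_j,l_j)$ with $k_j$ strictly increasing and $l_j \to \infty$. Putting $r(k_j) = l_j$, and $r(k) = k$ for other $k$, contradicts the hypothesis.

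Let finite sets $F_j$ increase to a dense invariant $*$-subalgebra over $\Qdb[i]$. Choose $m_1 < m_2 < \cdots$ so that the claim holds for $(F_j,2^{-j})$ when $k,l \geq m_j$. Inductively we find invariant unitaries $u_j$ such that $\Ad u_j \circ \psi_{m_j}$ and $\Ad u_{j+1} \circ \psi_{m_{j+1}}$ are within $2^{-j}$ on $F_j$. The limit extends to a unital morphism $\chi$. For $k \geq m_j$, the map $\psi_k$ is within $2^{2-j}$ on $F_j$ of a conjugate of $\chi$ by an invariant unitary. So $\psi \sim \iota\chi$.
\end{proof}

\section{The Rokhlin property modulo traces} \label{rokh}

In this section $B$ is admissible. For complex actions, results of the following kind are proved in \cite{MS,GHV} under restrictions on $T(B)$. Our first lemma is equivariant uniform property Gamma, which is known to allow passage from single traces to uniform estimates (see \cite{CETWW,SW}).

\begin{lemma} \label{gam} Let $t_1, \dots, t_m \geq 0$ have sum $1$. There are invariant projections $p_1, \dots, p_m \in B^\infty \cap B'$ with sum $1$, such that $\tau(p_j b) = t_j \tau(b)$ for all $b \in B$ and all limit traces $\tau$.
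\end{lemma}

\begin{proof} By (C1) we may inductively choose mutually commuting separable invariant $C^*$-subalgebras $D_1, D_2, \dots$ of $B^\infty \cap B'$, each containing a unital copy of $M_{2n}$. Let $f_l$ be a minimal projection of the copy in $D_l$, and set $x_l = \frac{1}{n} \sum_{g \in \Gamma} g(f_l)$. This is an invariant positive contraction. Each $g(f_l)$ is a minimal projection in a unital copy of $M_{2n}$. So every $\sigma \in T(D_l)$ satisfies
$$\sigma(x_l) = \frac{1}{2n}, \qquad \sigma(x_l^2) \geq \frac{1}{n^2} \sum_g \sigma(g(f_l)) = \frac{1}{2n^2} .$$
Thus $x_l$ has variance at least $1/(4n^2)$. If $X$ and $X'$ are independent random variables with the distribution of $x_l$, then for $|t| \leq 1$ we obtain
$$|\sigma(e^{itx_l})|^2 = \mathbb E \cos (t(X-X')) \leq 1 - \frac{t^2}{4} \, \mathbb E (X-X')^2 \leq 1 - \frac{t^2}{8n^2} .$$
An extreme trace of $C^*(D_1, \dots, D_L)$ is a product of traces on the $D_l$. Hence, given $K$, for $L$ large the invariant selfadjoint element $h_K = \frac{1}{K}(x_1 + \cdots + x_L)$ satisfies $|\sigma(e^{ikh_K})| < 1/K$ for all integers $1 \leq |k| \leq K$ and all $\sigma \in T(B^\infty \cap B')$. So for continuous $2\pi$-periodic $f$, the numbers $\sigma(f(h_K))$ converge to the mean of $f$, uniformly in $\sigma$.

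Given $\delta > 0$, apply this to $m$ disjointly supported functions with values in $[0,1]$ and means greater than $t_j - \delta$. We obtain orthogonal invariant positive contractions $y_j \in B^\infty \cap B'$ with $\sigma(y_j) \geq t_j - \delta$ for all $\sigma$. For $b \in B_+$ and a limit trace $\tau$, the functional $\tau(\, \cdot \, b)$ is positive and tracial on $B^\infty \cap B'$. So $\tau(y_j b) \geq (t_j - \delta)\tau(b)$. A diagonal argument gives such elements $p_j$ with $\delta = 0$. Taking $b = 1$ shows that $\sum_j p_j = 1$. Hence the $p_j$ are projections, and the inequalities are equalities.
\end{proof}

The next proof is in the spirit of the stability argument in \cite{Jo}, and of Hilbert's Theorem 90.

\begin{lemma} \label{vn} Let $\tau \in T(B)$ be $\Gamma$-invariant, let $N = \pi_\tau(B)''$, and let $N^\omega$ be a tracial ultrapower. There is a unital morphism $M_\Gamma \to P = N^\omega \cap N'$.
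\end{lemma}

\begin{proof} The algebra $N$ is injective and of type II$_1$, with separable predual. So $N = Z(N) \bar\otimes R$, where $R$ is the hyperfinite II$_1$ factor \cite{Con}.

Let $g \in G \setminus \{1\}$. If $b \in N$ satisfies $yb = b \, g(y)$ for all $y \in N$, then $b = 0$. Indeed otherwise the partial isometry in its polar decomposition is a unitary $w$ of $zN$, for a nonzero central projection $z$, and $w^* y w = z \, g(y)$. Taking $y = z$ gives $z \leq g(z)$, so that $g(z) = z$. The trace $\tau(z \, \cdot \,)/\tau(z)$ then contradicts strong outerness.

The same conclusion holds if $ya = a \, g(y)$ is assumed only for $y \in R_0' \cap N$, where $R_0$ is a unital matrix subalgebra of $R$. Indeed if $(f_{ij})$ are matrix units for $R_0$, then the last paragraph applies to $b_{ij} = \sum_l f_{li} \, a \, g(f_{jl})$, and $a = \sum_{i,j} f_{ii} \, b_{ij} \, g(f_{ij})$.

Claim 1: given a finite set $S \subset N^\omega$ and elements $y_g \in N^\omega$, there is a unitary $u \in P \cap S'$ with
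$${\rm Re} \sum_{g \in G \setminus \{1\}} \tau(u^* g(u) \, y_g) \geq 0 .$$
To see this choose unital matrix algebras $R_k \subset R$ with $N \cup S \subset \prod_\omega (Z(N) \otimes R_k)$. Fix $k$, and consider the $\| \cdot \|_2$-closed convex hull of the tuples $(u^* g(u))_{g \in G \setminus \{1\}}$, for unitaries $u \in R_k' \cap N$. It is preserved by the isometries $(a_g) \mapsto (u^* a_g \, g(u))$. Its element of least norm is fixed by these, and so is $0$ by the last paragraph. Hence if $y_g = (y_{g,k})_k$, there is a unitary $u_k \in R_k' \cap N$ with ${\rm Re} \sum_{g} \tau(u_k^* g(u_k) y_{g,k}) > -1/k$. Take $u = (u_k)$.

Claim 2: if $V$ is a finite $\Gamma$-set and $e \precsim f$ are invariant projections in $\tilde P = P \otimes M_V$, then there is an invariant $w \in \tilde P$ with $w^* w = e$ and $ww^* \leq f$. Take a maximal invariant partial isometry $w \in f \tilde P e$, and set $e' = e - w^*w$ and $f' = f - ww^*$. By maximality and polar decomposition, $f' \tilde P e'$ has no nonzero invariant element. So $\sum_{g \in \Gamma} g(x) = 0$ for all $x \in f' \tilde P e'$. Comparing this with the same equation for $ix$ gives $\sum_{g \in G} g(x) = 0$. Apply the latter to $ux$, where $u \in P$ is a unitary commuting with the entries of $f'$. Multiplying by $u^*$ on the left and $x^*$ on the right, and taking traces, we get
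$$\| x \|_2^2 + \sum_{g \in G \setminus \{1\}} \tau(u^* g(u) \, y_g) = 0 , \qquad y_g = (\id \otimes {\rm tr})(g(x)x^*) .$$
By Claim 1, $x = 0$. Thus $f' \tilde P e' = 0$. Since $\tilde P$ is finite we have $e' \precsim f'$, and so $e' = 0$.

Now take a maximal family of nonzero morphisms $M_\Gamma \to P$ with orthogonal ranges. Suppose that their sum takes $1$ to $1-p$, where $p \neq 0$. Using algebras $R_k$ as above we see that $P \cap \{p\}'$, and hence $pPp$, contains a unital copy of $M_{n^2}$. Let $f$ be a minimal projection of the copy in $pPp$. Then $e = \bigvee_{g \in \Gamma} g(f)$ is nonzero and invariant, and its center valued trace in $pPp$ is at most $1/n$. So we may apply Claim 2, with $V = \{*\} \sqcup \Gamma$, to $e \otimes \sum_{s \in \Gamma} e_{s,s}$ and $p \otimes e_{*,*}$. This gives $w_s \in pPe$, for $s \in \Gamma$, with $w_s^* w_t = \delta_{s,t} \, e$ and $g(w_s) = w_{gs}$. The morphism $e_{s,t} \mapsto w_s w_t^*$ contradicts maximality.
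\end{proof}

\begin{theorem} \label{rok} For every separable $S \subset B^\infty$ there is a unital morphism $M_\Gamma \to B^\infty$ whose range commutes with $S$.
\end{theorem}

\begin{proof} Fix a finite set $F \subset B$ and $\epsilon > 0$. For a family $v = (v_{s,t})_{s,t \in \Gamma}$ of contractions, let $\Delta(v)$ be the sum of the elements $d^*d$, as $d$ runs through
$$v_{s,t} v_{s',t'} - \delta_{t,s'} v_{s,t'}, \quad v_{s,t}^* - v_{t,s}, \quad 1 - \sum_s v_{s,s}, \quad g(v_{s,t}) - v_{gs,gt}, \quad [b,v_{s,t}] ,$$
for all indices in $\Gamma$ and all $b \in F$. It suffices to find $v$ in $B$ with $\tau(\Delta(v)) < \epsilon$ for all $\tau \in T(B)$. Indeed we may then do this in the $k$th coordinate with $\epsilon = 1/k$, taking for $F$ the $k$th coordinates of the first $k$ terms of a dense sequence in $S$.

Each $\tau \in T(B)$ is dominated by $n$ times an invariant trace. So by Lemma \ref{vn} and Kaplansky's density theorem, $\inf_v \tau(\Delta(v)) = 0$ for each $\tau$. By the minimax theorem there are families $v^1, \dots, v^m$ in $B$ and convex weights $t_j$ with
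$$\max_{\tau \in T(B)} \; \sum_j t_j \, \tau(\Delta(v^j)) < \epsilon .$$
Take $p_j$ as in Lemma \ref{gam} and set $\tilde v_{s,t} = \sum_j p_j v^j_{s,t} \in B^\infty$. Since the $p_j$ are invariant and commute with $B$, we have $\Delta(\tilde v) = \sum_j p_j \Delta(v^j)$. So the supremum of the limit traces at $\Delta(\tilde v)$ is less than $\epsilon$. A sufficiently late coordinate of a contractive lift of $\tilde v$ is the desired $v$.
\end{proof}

Write $e_g$ for the image of $e_{g,g}$. We call these {\em Rokhlin projections for $S$}. They sum to $1$ and satisfy $h(e_g) = e_{hg}$. Also $\tau(e_g x) = \tau(x)/n$ for all $x \in S$ and $\tau \in T(B^\infty)$. We now average over them as in \cite{Iz}.

\begin{corollary} \label{tr} Let $B$ be admissible.
\begin{itemize}
\item [(1)] If $\theta, \theta'$ are morphisms from a separable nuclear $\Gamma$-algebra into $B^\infty$ which agree on all traces, then $\theta \sim \theta'$.
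\item [(2)] If $S$ is a separable invariant $C^*$-subalgebra of $B_\infty$, then each invariant unitary in $B^\infty \cap q(S)'$ lifts to an invariant unitary in $B_\infty \cap S'$.
\item [(3)] The map $\KG(\Cdb,J_B) \to \KG(\Cdb,B_\infty)$ is injective.
\end{itemize}
\end{corollary}

\begin{proof} In (1) and (2) we take Rokhlin projections for a separable invariant algebra containing all the elements of $B^\infty$ involved.

(1)\ By (C2) there is a unitary $u$ conjugating $\theta$ to $\theta'$. Each $g(u)$ does the same, and hence so does the invariant unitary $\sum_g e_g \, g(u)$.

(2)\ Write the unitary as $u = e^k$ as in (C2). Then $k' = \sum_g e_g \, g(k)$ is invariant and skewadjoint, commutes with $q(S)$, and $e^{k'} = \sum_g e_g \, g(u) = u$. Lift $k'$ by (C3), take the skewadjoint part, average over $\Gamma$, and exponentiate.

(3)\ The kernel is the range of the index map, whose domain consists of classes of invariant unitaries in the algebras $B^\infty \otimes M_V$. These unitaries lift, by (2) applied to the admissible algebras $B \otimes M_V$.
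\end{proof}

\section{Lifting equivariant homomorphisms} \label{lifts}

In this section $B$ is admissible, $J = J_B$, and $A$ is a unital simple separable nuclear $\Gamma$-algebra (possibly $\Cdb$). We fix a unital morphism $\theta : A \to B^\infty$. A {\em lift} is a unital morphism $\psi : A \to B_\infty$ with $q\psi = \theta$. Thus lifts are the unital splittings of
$$0 \longrightarrow J \longrightarrow E \overset{p}{\longrightarrow} A \longrightarrow 0, \qquad E = q^{-1}(\theta(A)), \quad p = \theta^{-1} q .$$
Two lifts define a class $[\psi,\psi'] \in \KG(A,J)$, whose image in $\KG(A,E)$ is $[\psi] - [\psi']$. By split exactness, one of these vanishes if and only if the other does.

To make room for degenerate representations we pass to $2 \times 2$ matrices. Let $E' = (E \oplus 0) + M_2(J) \subset M_2(B_\infty)$, and write $p$ for its quotient map onto $A$ too. A {\em weak lift} is a morphism $A \to E'$ which splits $p$. By (K2) and the five lemma we may identify $\KG(A,E)$ with $\KG(A,E')$.

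We also need to pass to separable subalgebras. Theorem \ref{rok} gives a copy of $M_\Gamma$ commuting with $\theta(A)$, and hence a unital morphism
$$\Theta : (A \oplus \Cdb) \otimes M_\Gamma \to M_2(B^\infty), \qquad (a,\lambda) \otimes y \mapsto \theta(a) y \oplus \lambda y .$$
Call a separable invariant $C^*$-subalgebra $L$ of $M_2(B_\infty)$ {\em good} if it contains $M_2(\Cdb)$, if $q(L)$ contains the range of $\Theta$, and if $I = L \cap M_2(J)$ is nonzero, stable and $\cZ$-stable. Every separable set lies in a good $L$. Indeed start with a separable invariant $L_1$ which contains the set and has the first two properties. Given $L_k$, use (C4) to put $L_k \cap M_2(J)$ inside a nonzero separable stable $\cZ$-stable $I_k \subset M_2(J)$, and let $L_{k+1}$ be generated by $L_k$ and the translates of $I_k$. Then $L = \overline{\bigcup_k L_k}$ has $I = \overline{\bigcup_k I_k}$.

For good $L$ the map $\Theta$ is full in $q(L)$. This is because a nonzero ideal of its domain contains $(1,0) \otimes 1$ or $(0,1) \otimes 1$, and the images of these are full in $M_2(\Cdb)$. So the composite of $\Theta$ with $q(L) \to M(I)/I$ is full. In particular $E_0 = L \cap E'$ embeds in $M(I)$. Weak lifts with range in $L$ are therefore the same as representations $\psi$ of $A$ on the module $I$ with $\psi(p(x)) \equiv x$ for $x \in E_0$.

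\begin{lemma} \label{abs} Let $L$ be good, and let $\sigma$ be a representation of $A$ on a module $H$ over $I$. There are invariant unitaries $W_k : I \oplus H \to I$ such that, for each $x \in E_0$, the elements $W_k (x \oplus \sigma(p(x))) W_k^* - x$ lie in $I$ and converge to $0$.
\end{lemma}

\begin{proof} Let $K$ be the sum of countably many copies of $H$, and $K'$ the sum of countably many copies of $K$. Write $\rho$ for the multiple of $\sigma \circ p$ on either of these. Extend the representation of $A$ on $K'$ to a unital $*$-homomorphism of $(A \oplus \Cdb) \otimes C(\Gamma)$, with the diagonal subalgebra $C(\Gamma)$ of $M_\Gamma$ acting by evaluation at $1$. If we ignore the action, $K'$ is a direct summand of the Hilbert module $I$, by Kasparov's stabilization theorem. On its complement we use any character. So (C5) provides an adjointable $v : K' \to I$ with
$$v^* v \equiv 1, \qquad e v \equiv v, \qquad xv \equiv v \rho(x), \quad x \in E_0 ,$$
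where $e \in L$ lifts $\Theta(1 \otimes e_{1,1})$. Each translate $g(v)$ satisfies the same relations with $g(e)$ in place of $e$. Hence $g(v)^* h(v) \equiv 0$ if $g \neq h$. It follows that the invariant operator $V = n^{-1/2} \sum_g g(v)$ satisfies $V^*V \equiv 1$ and $xV \equiv V\rho(x)$.

Let $S_k : K \to K'$ be the $k$th inclusion. We have $\| T S_k \| \to 0$ for compact $T$. So for large $k$ we may define invariant isometries $V_k = V S_k |V S_k|^{-1}$, and the operators $x V_k - V_k \rho(x)$ are compact and converge to $0$. Let $Y : K \oplus H \to K$ be the shift, an invariant unitary which intertwines the representations. Then
$$W_k(\xi,\eta) = (1 - V_k V_k^*) \xi + V_k Y(V_k^* \xi, \eta)$$
defines unitaries with the stated properties.
\end{proof}

\begin{theorem} \label{lift} In the above setting:
\begin{itemize}
\item [(1)] If $\psi$ and $\psi'$ are lifts with $[\psi,\psi'] = 0$, then $\psi \sim \psi'$.
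\item [(2)] If $s \in \KG(A,E)$ satisfies $p_* s = [\id_A]$, and its image in $\KG(A,B_\infty)$ is unital, then $s = [\psi]$ for some lift $\psi$.
\end{itemize}
\end{theorem}

\begin{proof} We first claim that weak lifts $\psi, \psi'$ with $[\psi,\psi'] = 0$ are approximately conjugate by invariant unitaries in $1 + M_2(J)$. Choose a good $L$ containing their ranges, and so large that the class vanishes in $\KG(A,I)$. Take $\sigma$ and $u_k$ from Lemma \ref{stab} (2), and then $W_k$ from Lemma \ref{abs}. Both weak lifts take values in $E_0$, so that
$$\Ad W_k \circ (\psi \oplus \sigma) \to \psi, \qquad \Ad W_k \circ (\psi' \oplus \sigma) \to \psi' .$$
Hence the unitaries $W_k u_k W_k^* \in 1 + I$ prove the claim.

(1)\ Apply the claim to $\psi \oplus 0$ and $\psi' \oplus 0$. The unitaries asymptotically commute with $1 \oplus 0$. Compressing them and taking polar decompositions gives $\psi \approx \psi'$. Now use Lemma \ref{reind} (1).

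(2)\ Choose a good $L$ such that $s$ comes from some $s_0 \in \KG(A,E_0)$. Take $\sigma$ and $\rho$ as in (K3). Conjugating $\rho$ by one of the unitaries of Lemma \ref{abs} gives a weak lift $\psi_0$ into $E_0$. By exactness $s_0 - [\psi_0]$ is the image of some $y \in \KG(A,I)$. Write $y = [\Ad u \circ \pi, \pi]$ by Lemma \ref{stab} (1). Let $W$ be one of the unitaries of Lemma \ref{abs} for $\pi$, and set
$$\psi_1 = \Ad W \circ (\psi_0 \oplus \pi), \qquad w = W(1 \oplus u)W^* .$$
Then $\Ad w \circ \psi_1 \equiv \psi_1 \equiv \psi_0$. So $\psi_2 = \Ad w \circ \psi_0$ is a weak lift, and
$$[\psi_2,\psi_0] = [\Ad w \circ \psi_0, \Ad w \circ \psi_1] + [\Ad w \circ \psi_1, \psi_1] + [\psi_1,\psi_0] = y ,$$
since the first and last terms cancel. Thus $[\psi_2] = s$.

It remains to correct the unit. By hypothesis the class $[\psi_2(1), 1 \oplus 0]$ in $\KG(\Cdb,M_2(J))$ vanishes in $\KG(\Cdb,M_2(B_\infty))$. So it is zero, by Corollary \ref{tr} (3). Apply the claim with $A = \Cdb$. Two close invariant projections $e, f$ which agree modulo $M_2(J)$ are conjugate by the unitary part of $fe + (1-f)(1-e)$. So some invariant unitary in $1 + M_2(J)$ conjugates $\psi_2(1)$ to $1 \oplus 0$. It conjugates $\psi_2$ to $\psi \oplus 0$ for a lift $\psi$, without changing the class.
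\end{proof}

{\bf Remark.} For $\Fdb = \Cdb$ and trivial $G$ this is essentially in \cite{CGSTW}, where $\cZ$-stability is used to remove the summand $\sigma$. Szab\'o \cite{Sz} has shown in the complex case that it is not needed for that purpose. It matters for us to avoid it, since we do not assume that the real form or the action is $\cZ$-stable.

\section{The classification theorem} \label{class}

We identify $T(B \otimes \cQ)$ with $T(B)$. The difficulty in the next result is that a lift $A \to B_\infty$ is not determined by its traces and its class in $\KG(A,B_\infty)$. To apply Lemma \ref{reind} (3) we must single out one lift in a way that is unaffected by reparametrization. We do this by fixing a homotopy of $KK$-classes before passing to sequences.

\begin{theorem} \label{exist} Let $B$ be admissible, let $A$ be a unital simple separable nuclear $\Gamma$-algebra, and let $\kappa \in \KG(A,B)$ be unital. Let $\varphi : A \to B \otimes \cQ$ be a unital $*$-homomorphism, not necessarily equivariant, whose class is the image of $\kappa_c$ in $KK(A,B \otimes \cQ)$. Suppose that the map $\gamma : T(B) \to T(A)$ induced by $\varphi$ is equivariant. Then there is a unital morphism $\psi : A \to B$ which induces $\gamma$, with $\iota_*[\psi] = \iota_* \kappa$ in $\KG(A,B_\infty)$.
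\end{theorem}

\begin{proof} Let $D = C(\Gamma, B \otimes \cQ)$, with the action $(hf)(g) = h(f(h^{-1}g))$. Define unital morphisms $\Phi : A \to D$ and $j : B \to D$ by
$$\Phi(a)(g) = g \, \varphi(g^{-1}a), \qquad j(b)(g) = b \otimes 1 .$$
The group $\Gamma$ permutes the summands of $D$ simply transitively. So equivariant cycles over $D$, and homotopies of these, correspond exactly to their fibers at $1$. That is, evaluation at $1$ gives an isomorphism $\KG(A,D) \cong KK(A,B \otimes \cQ)$. By hypothesis we therefore have
\begin{equation} \label{eq1} [\Phi] = j_* \kappa \quad \text{in } \KG(A,D). \end{equation}
Consider the $\Gamma$-algebra
$$Y = \{ (a,f,b) \in A \oplus C([0,1],D) \oplus B \; : \; f(0) = \Phi(a), \; f(1) = j(b) \} .$$
It is the pullback of the extension $C([0,1],D) \to D \oplus D$ along $\Phi \oplus j$. By \eqref{eq1}, the image of $([\id_A],\kappa)$ in $\KG(A,D \oplus D)$ lifts to $\KG(A,C([0,1],D))$. By naturality of the boundary map, $([\id_A],\kappa)$ lifts to a class $y \in \KG(A,Y)$. We fix this class.

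By (C1) there is a unital $*$-homomorphism $\nu : B \otimes \cQ \to B^\infty$ which is the identity on $B$. The same is true of each $\nu_g = g \circ \nu \circ g^{-1}$. Take Rokhlin projections for the ranges of all the $\nu_g$, and define a unital morphism
$$\mu : D \to B^\infty, \qquad \mu(f) = \sum_g e_g \, \nu_g(f(g)) .$$
Then $\mu j$ is the inclusion of $B$. Since $\cQ$ has a unique trace,
\begin{equation} \label{eq2} \tau(\mu(f)) = \frac{1}{n} \sum_g (\tau_{|B} \otimes {\rm tr})(f(g)), \qquad \tau \in T(B^\infty) . \end{equation}
Put $\theta = \mu\Phi$. By \eqref{eq2} and the equivariance of $\gamma$ we have $\tau \circ \theta = \gamma(\tau_{|B})$.

Let $E = q^{-1}(\theta(A))$ as in Section \ref{lifts}, and let
$$Y' = \{ (a,f,b) \in A \oplus C([0,1],B^\infty) \oplus B_\infty \; : \; f(0) = \theta(a), \; f(1) = q(b) \} .$$
We map $Y$ to $Y'$ by $(a,f,b) \mapsto (a,\mu \circ f,\iota(b))$, and we map $E$ to $Y'$ using constant paths. The kernel of $Y' \to A$ contains $J_B$ as an ideal, with quotient the contractible algebra $C_0((0,1],B^\infty)$. So by (K2) and the five lemma, $\KG(A,E) \to \KG(A,Y')$ is an isomorphism. Let $s \in \KG(A,E)$ correspond to the image of $y$. Then $p_* s = [\id_A]$, and the image of $s$ in $\KG(A,B_\infty)$ is $\iota_* \kappa$. By Theorem \ref{lift} (2) there is a lift $\Psi$ of $\theta$ with $[\Psi] = s$.

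Let $r$ be a reparametrization. By \eqref{eq2}, $r^*\mu$ and $\mu$ agree on traces. So by Corollary \ref{tr} (1) an invariant unitary conjugates $r^*\mu$ to $\mu$. It commutes with $B$, because $r^* \mu j = \mu j$. By Corollary \ref{tr} (2) it lifts to an invariant unitary $w \in B_\infty \cap B'$. The morphism $R = \Ad w \circ r^*$ of $B_\infty$ fixes $B$ pointwise, and the induced morphism of $B^\infty$ fixes $\mu(D)$ pointwise. So $R$ acts compatibly on $E$ and $Y'$, and it fixes the image of $Y$ pointwise. Hence $R_* s = s$. Thus $R\Psi$ and $\Psi$ are lifts of $\theta$ with the same class in $\KG(A,E)$. By Theorem \ref{lift} (1) we get $r^*\Psi \sim R\Psi \sim \Psi$.

Lemma \ref{reind} (3) now gives a unital morphism $\psi : A \to B$ with $\iota\psi \sim \Psi$. So $\iota_*[\psi] = \iota_*\kappa$. Since each trace on $B$ extends to a limit trace, $\psi$ induces $\gamma$.
\end{proof}

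The next theorem does not require the UCT. Its proof follows the strategy of Schafhauser's $KK$-rigidity theorem \cite{Sch2}. The idea of reducing classification to UHF-stable algebras is due to Winter \cite{W2}.

\begin{theorem} \label{desc} Let $A$ and $B$ be admissible, and let $\kappa \in \KG(A,B)$ be unital and invertible. Suppose that there is a $*$-isomorphism $\varphi : A \otimes \cQ \to B \otimes \cQ$, not necessarily equivariant, with $[\varphi] = \kappa_c \otimes [\id_{\cQ}]$, which induces an equivariant map $\gamma : T(B) \to T(A)$. Then there is an equivariant $*$-isomorphism $\alpha : A \to B$ which induces $\gamma$, with $\iota_*[\alpha] = \iota_*\kappa$.
\end{theorem}

\begin{proof} Apply Theorem \ref{exist} to $\kappa$ and the restriction of $\varphi$ to $A$, and also to $\kappa^{-1}$ and the restriction of $\varphi^{-1}$ to $B$. We get unital morphisms $\psi : A \to B$ and $\zeta : B \to A$ inducing $\gamma$ and $\gamma^{-1}$, with $\iota_*[\psi] = \iota_*\kappa$. In the following two claims $C$ is $A$ or $B$, and $\chi, \chi' : B \to C_\infty$ are unital morphisms.

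Claim 1: if $q\chi = q\chi'$, then $[\chi\psi,\chi'\psi] = [\chi,\chi'] \circ \kappa$ in $\KG(A,J_C)$. Indeed $[\psi]$ and $\kappa$ have the same image in $\KG(A,B_1)$, for some separable invariant subalgebra $B_1$ of $B_\infty$ containing $B$. By Lemma \ref{reind} (2), $[\chi,\chi']$ is the restriction of a class in $\KG(B_1,J_C)$. The claim follows.

Claim 2: if $\chi\psi \sim \chi'\psi$ then $\chi \sim \chi'$. We may assume that $\chi\psi = \chi'\psi$. Since $\gamma$ is one-to-one, $q\chi$ and $q\chi'$ agree on traces. So they are conjugate by an invariant unitary, by Corollary \ref{tr} (1). This unitary commutes with $q\chi\psi(A)$, and by Corollary \ref{tr} (2) it lifts to an invariant unitary commuting with $\chi\psi(A)$. Thus we may assume in addition that $q\chi = q\chi'$. By Claim 1, $[\chi,\chi'] \circ \kappa = 0$. So $[\chi,\chi'] = 0$, and Theorem \ref{lift} (1) proves the claim.

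The morphism $\zeta\psi$ acts as the identity on $T(A)$. So by Corollary \ref{tr} we may conjugate $\iota\zeta$ to a unital morphism $\chi_0 : B \to A_\infty$ with $q\chi_0\psi = q\iota$. Let $x = [\iota,\chi_0\psi] \in \KG(A,J_A)$. Both entries are unital, so $x \circ [1_A] = 0$, and hence $x \circ \kappa^{-1} \circ [1_B] = 0$. Apply Theorem \ref{lift} (2) to the sum of $[\chi_0]$ and the image of $x \circ \kappa^{-1}$. This gives a lift $\chi_1$ of $q\chi_0$ with $[\chi_1,\chi_0] = x \circ \kappa^{-1}$. By Claim 1, $[\chi_1\psi,\chi_0\psi] = x$. Thus $[\chi_1\psi,\iota] = 0$, and so $\chi_1\psi \sim \iota$.

For each reparametrization $r$ we now have $r^*\chi_1\psi \sim r^*\iota = \iota \sim \chi_1\psi$. By Claim 2, $r^*\chi_1 \sim \chi_1$. Lemma \ref{reind} (3) gives a unital morphism $\chi_2 : B \to A$ with $\iota\chi_2 \sim \chi_1$, so that $\chi_2\psi \approx \id_A$. Then $\psi\chi_2\psi \approx \psi$. By Lemma \ref{reind} (1), and Claim 2 with $C = B$, we obtain $\psi\chi_2 \approx \id_B$.

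Elliott's intertwining argument, carried out with invariant unitaries, now gives sequences $\Ad u_k \circ \psi$ and $\Ad v_k \circ \chi_2$ which converge pointwise to mutually inverse maps. These limits are equivariant. If $\alpha$ is the first of them then $\alpha \approx \psi$. So $\alpha$ induces $\gamma$, and $\iota\alpha \sim \iota\psi$.
\end{proof}

{\bf Remark.} It follows that $\alpha$ and $\kappa$ induce the same maps on equivariant $K$-theory, and in the real case on united $K$-theory. Indeed put $x = [\alpha] - \kappa$. Since $\iota_* x = 0$, by (K2) there is a class in $\KG(A,c_0(B))$ all of whose coordinates are $x$. The $K$-groups of $c_0(B)$ are algebraic direct sums of copies of those of $B$, and a constant sequence in such a sum is zero.

\medskip

We recall the complex classification theorem \cite{GLN,EGLN,TWW,CETWW,CGSTW}. Let $A$ and $B$ be classifiable. Suppose that $\lambda : K_*(A) \to K_*(B)$ is an isomorphism preserving the class of the unit, and that $\gamma : T(B) \to T(A)$ is an affine homeomorphism. We say that these are {\em compatible} if $\tau(\lambda(x)) = \gamma(\tau)(x)$ for $x \in K_0(A)$ and $\tau \in T(B)$. The theorem says that each compatible pair is induced by a $*$-isomorphism.

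\begin{theorem} \label{main} Let $G$ be a finite group. Let $A$ and $B$ be stably finite classifiable $C^*$-algebras (resp.\ real forms of such algebras), with strongly outer actions of $G$. The following are equivalent:
\begin{itemize}
\item [(1)] There is a $G$-equivariant $*$-isomorphism $A \to B$.
\item [(2)] There are an invertible class $\kappa$ in the complex (resp.\ real) group $KK^G(A,B)$ which takes $[1_A]$ to $[1_B]$, and a $\Gamma$-equivariant affine homeomorphism $\gamma : T(B) \to T(A)$ which is compatible with $K_*(\kappa_c)$.
\end{itemize}
In the real case, traces and strong outerness refer to the complexifications. The isomorphism may be chosen to induce $\gamma$, and the same map as $\kappa$ on $K$-theory.
\end{theorem}

\begin{proof} Clearly (1) implies (2). For the converse we pass to the associated admissible $\Gamma$-algebras. By the complex theorem there is a $*$-isomorphism $\varphi$ between them which induces $K_*(\kappa_c)$ and $\gamma$. The classes $[\varphi \otimes \id_{\cQ}]$ and $\kappa_c \otimes [\id_{\cQ}]$ agree on $K$-theory. Since $K_*(B \otimes \cQ)$ is divisible, they are equal by the UCT. Now apply Theorem \ref{desc} and the Remark after it.
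\end{proof}

The {\em united $K$-theory} $K^{CRT}(A)$ of a real $C^*$-algebra consists of its real, complex and self-conjugate $K$-groups, with the natural operations between them. We need two facts from \cite{Boe} about separable real $C^*$-algebras. First, if $A_c$ is nuclear and satisfies the UCT then each homomorphism $K^{CRT}(A) \to K^{CRT}(B)$ is induced by a real $KK$-class. Second, a real class $\kappa$ is invertible if $\kappa_c$ is invertible.

\begin{corollary} \label{real} {\rm (The real classification theorem)} \ Let $A$ and $B$ be real $C^*$-algebras with classifiable complexifications. Then $A \cong B$ if and only if there are an isomorphism $K^{CRT}(A) \to K^{CRT}(B)$ taking $[1_A] \in KO_0(A)$ to $[1_B]$, and a compatible affine homeomorphism $T(B_c) \to T(A_c)$ which intertwines the involutions given by the real structures.
\end{corollary}

\begin{proof} Necessity is clear. If there are no traces then the complexifications are purely infinite, and the result is in \cite{BRS}. Otherwise lift the isomorphism to a real class $\kappa$. By the complex UCT $\kappa_c$ is invertible, and hence so is $\kappa$. Apply Theorem \ref{main} with $G$ trivial, in which case strong outerness is vacuous.
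\end{proof}

{\bf Remarks.} 1)\ A unital simple real $C^*$-algebra whose complexification is not simple is a complex algebra regarded as a real one. A real isomorphism between two such algebras is complex linear or conjugate linear. So this case reduces to the complex theorem.

\smallskip

2)\ We do not determine the range of the invariants here. Nor do we treat nonunital algebras, or actions which are not strongly outer.

\section{Real structure in some standard algebras} \label{ex}

Strongly self-absorbing $C^*$-algebras are not known to satisfy the UCT, but Theorem \ref{desc} still applies to them.

\begin{corollary} \label{ssa} Let $\cD$ be a stably finite strongly self-absorbing $C^*$-algebra.
\begin{itemize}
\item [(1)] Let $D$ be a real form of $\cD$, and let $A$ be a real $C^*$-algebra such that $A_c$ is unital, simple, separable, nuclear, stably finite and $\cD$-stable. Then $A \cong A \otimes D$.
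\item [(2)] $\cD$ has at most one real structure up to conjugacy, and $\cZ$ has exactly one.
\end{itemize}
\end{corollary}

\begin{proof} (1)\ The algebra $\cD$ is simple, nuclear and $\cZ$-stable \cite{W1}, so $A_c$ and $A_c \otimes \cD$ are admissible (with $G$ trivial). Let $\kappa$ be the class of $a \mapsto a \otimes 1$. By \cite{DW,W1} the complexification of this map is asymptotically unitarily equivalent to an isomorphism $\varphi$. So $\kappa_c = [\varphi]$, the class $\kappa$ is invertible, and $\varphi$ induces an equivariant map on traces. Apply Theorem \ref{desc} to $\varphi \otimes \id_{\cQ}$.

(2)\ If $D$ and $D'$ are real forms then $D \cong D \otimes D' \cong D'$ by (1). Stacey constructed a real form of $\cZ$ in \cite{St2}.
\end{proof}

In particular every real form of a stably finite classifiable algebra absorbs the real Jiang--Su algebra.

For an infinite supernatural number $\mathfrak m$, let $R_{\mathfrak m}$ be the corresponding infinite tensor product of real matrix algebras.

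\begin{corollary} \label{uhf} If the exponent of $2$ in $\mathfrak m$ is $0$ or $\infty$, then $R_{\mathfrak m}$ is the only real form of the UHF algebra of type $\mathfrak m$, up to isomorphism. Otherwise there are exactly two, namely $R_{\mathfrak m}$ and $R_{\mathfrak m/2} \otimes \Hdb$.
\end{corollary}

\begin{proof} Let $A$ be a real form, and identify $\Lambda = K_0(A_c)$ with a subgroup of $\Qdb$ by the trace. We use the exact sequence
$$\cdots \to KO_{j-1}(A) \overset{\eta}{\longrightarrow} KO_j(A) \overset{c}{\longrightarrow} K_j(A_c) \overset{r\beta^{-1}}{\longrightarrow} KO_{j-2}(A) \overset{\eta}{\longrightarrow} \cdots $$
(see \cite{Schr,Boe}). Here $\beta$ is the Bott map and $\eta^3 = 0$. If $\epsilon$ denotes conjugation then $\epsilon c = c$, $cr = 1 + \epsilon$ and $\epsilon\beta = -\beta\epsilon$. In our case $\epsilon$ is the identity on $\Lambda$ and the odd complex groups vanish. So if $4 \nmid j$ then $c = 0$ in degree $j$, and $KO_j(A) = \eta \, KO_{j-1}(A)$. If $4 \mid j$ then the kernel of $c$ is $\eta^3 KO_{j-3}(A) = 0$, and its range is $\Lambda$ or $2\Lambda$. If $c$ is not onto in degree $-4$ then $r$ is onto in that degree. In that case $KO_{-2}(A) = \eta^2 KO_{-4}(A) = 0$, since $\eta r = 0$, and so $c$ is onto in degree $0$.

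Suppose that $c$ is onto in degree $0$. Then $KO_0(A) \cong \Lambda \cong KO_0(R_{\mathfrak m})$. By the Milnor sequence this isomorphism is induced by a unital real class $\kappa \in KK(R_{\mathfrak m},A)$. Its complexification is invertible by the UCT, so $\kappa$ is invertible. By Theorem \ref{main}, $A \cong R_{\mathfrak m}$.

In the other case $1 \in 2\Lambda \neq \Lambda$, so the exponent of $2$ is finite and nonzero. Since $c$ is onto in degree $-4$, the first case applies to $A \otimes \Hdb$. Hence
$$M_4(A) \cong A \otimes \Hdb \otimes \Hdb \cong R_{2\mathfrak m} \otimes \Hdb \cong M_4(R_{\mathfrak m/2} \otimes \Hdb) .$$
The resulting $KK$-equivalence between $A$ and $R_{\mathfrak m/2} \otimes \Hdb$ is unital, because $KO_0(A)$ is torsion free. So these algebras are isomorphic by Theorem \ref{main}. Finally, the range of $c$ in degree $0$ is $\Lambda$ for $R_{\mathfrak m}$, and $2\Lambda$ for $R_{\mathfrak m/2} \otimes \Hdb$. So these two forms are distinct when $2\Lambda \neq \Lambda$.
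\end{proof}

For $\cZ$ and for UHF algebras the condition on traces in Theorem \ref{main} is automatic, since the trace is unique and $K_0$ is a subgroup of $\Qdb$. Thus we also obtain:

\begin{corollary} Two strongly outer actions of a finite group $G$ on $\cZ$, or on an infinite dimensional UHF algebra, are conjugate if and only if there is a unital $KK^G$-equivalence between them.
\end{corollary}

\end{document}
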